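\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\phat}{^{\scriptscriptstyle\wedge}_{p}}
\newcommand{\ang}[1]{\langle #1\rangle}
\let\sma\wedge
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\aC}{\mathcal{C}}
\newcommand{\aG}{\mathcal{G}}
\newcommand{\aH}{\mathcal{H}}
\newcommand{\aO}{\mathcal{O}}
\newcommand{\aP}{\mathcal{P}}
\newcommand{\Rb}{\bar R}
\newcommand{\Zp}{\bZ_{(p)}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\can}{can}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Rognes Conjecture}
\newtheorem*{mainl}{Localization Theorem}
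\newtheorem*{mainq}{Lichtenbaum--Quillen Theorem}
\newtheorem*{maind}{D\'evissage Theorem}
\numberwithin{equation}{section}
\makeatletter\let\c@equation\c@thm\makeatother

\begin{document}

\title[The algebraic $K$-theory of Johnson--Wilson theory]
{The localization sequence for the algebraic $K$-theory of Johnson--Wilson theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rognes conjectured a cofiber sequence
$K(BP\ang{n-1})\to K(BP\ang n)\to K(E(n))$. It holds for $n=1$ and fails
rationally for $n\geq2$. For $n\geq 2$ we show that it holds in high degrees
with coefficients in a finite complex of type $m$ if and only if $m>n$, that
it holds $K(m)$-locally if and only if $m>n$, and that the first integral
obstruction lies in degree $2p-1$. We deduce the positive statement from a
Lichtenbaum--Quillen theorem for the Johnson--Wilson and Morava $E$-theories
of all heights.
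\end{abstract}

\maketitle

\section*{Introduction}

Trace methods compute the algebraic $K$-theory of connective ring spectra,
whereas the ring spectra that govern the layers of the chromatic tower are
periodic. Localization sequences connect the two. Ausoni and Rognes
\cite{AR02} proposed to reach the $K$-theory of the Johnson--Wilson spectrum
$E(n)=BP\ang n[v_n^{-1}]$ at a prime $p$ through that of the truncated
Brown--Peterson spectra. Since $BP\ang n/v_n=BP\ang{n-1}$, the expected
relation was the following.

\begin{conj}
Restriction of scalars along $BP\ang n\to BP\ang{n-1}$ and extension of
scalars along $BP\ang n\to E(n)$ induce a cofiber sequence
\[
K(BP\ang{n-1})\longrightarrow K(BP\ang n)\longrightarrow K(E(n)).
\]
The same holds for the $p$-completions of the three ring spectra.
\end{conj}

The case $n=0$ is due to Quillen \cite{Quillen}. Blumberg and Mandell
\cite{BM} proved the case $n=1$ by a d\'evissage theorem, which has since been
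extended in several directions \cite{Barwick,BL,AGH,BurklundLevy}. Antieau,
Barthel, and Gepner \cite{ABG} disproved the conjecture for all $n\geq2$,
using classes detected in rational Hochschild homology. On the other hand,
the purity theorem \cite{LMMT,CMNN} implies that the conjecture holds after
localization at a telescope $T(m)$ with $m>n$. These results do not address
the heights $1\leq m\leq n$. They also do not say whether the sequence can be
used to compute the groups $V_iK(E(n))$ for a finite complex $V$, which was
its purpose.

We answer both questions. We use the $E_3$ forms of $BP\ang n$ constructed by
Hahn and Wilson \cite{HW}. The composite in the conjecture is canonically
null, so the cofiber of the first map maps to $K(E(n))$. Let $D_n$ be the
cofiber of this comparison map, and let $D_n'$ be its analogue for the
$p$-completed rings. The conjecture asserts that these \emph{defects} are
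contractible. We call a spectrum \emph{bounded above} if its homotopy groups
vanish in all sufficiently high degrees.

\begin{mainl}
Let $n\geq2$, let $0\leq m<\infty$, and let $D$ be $D_n$ or $D'_n$.
\begin{enumerate}
\item[(i)] For a finite $p$-local complex $V$ of type $m$, the spectrum
$V\sma D$ is bounded above if and only if $m>n$.
\item[(ii)] $K(m)_*D=0$ if and only if $m>n$.
\item[(iii)] $D$ is $T(n)$-locally equivalent to the cofiber of
$K(BP\ang{n-1})\to K(BP\ang{n-1}[z])$, where $z$ is a polynomial generator
whose degree is the least positive integer congruent to $-|v_n|$ modulo
$|v_{n-1}|$.
\item[(iv)] $\pi_iD_n=0$ for $i<2p-1$, and
$\pi_{2p-1}D_n\cong\pi_{2p-2}E(n)/\pi_{2p-2}BP\ang n$, a free $\Zp$-module of
infinite rank.
\end{enumerate}
\end{mainl}

Thus the conjecture is true in high degrees modulo $(p,v_1,\dotsc,v_n)$, at
every height, and $v_n$ cannot be left off this list. For $V$ of type $n+1$,
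the spectrum $V\sma K(BP\ang{n-1})$ is bounded above \cite{HW}, and so
\[
V_iK(BP\ang n)\xrightarrow{\ \cong\ }V_iK(E(n))\qquad\text{for }i\gg0.
\]
In (ii), the vanishing for $m>n$ is the purity theorem and the case $m=0$ is
the rational failure found in \cite{ABG}. The spectrum in (iii) is a relative
$K$-theory of connective rings, and is accessible to trace methods \cite{LM}.

The positive half of (i) comes from the next theorem. Hahn and Wilson proved
the corresponding statement for $BP\ang n$; see also \cite{AK}. For Morava
$E$-theory it is a case of a conjecture of Ausoni and Rognes \cite{AR08}. To
our knowledge it is new for all $n\geq2$.

\begin{mainq}
Let $n\geq1$. Let $\Lambda$ be $E(n)$, $E(n)\phat$, or the Morava $E$-theory
of a height $n$ formal group over a finite or algebraically closed field of
characteristic $p$. Then the fiber of
$K(\Lambda)_{(p)}\to L_{n+1}^fK(\Lambda)$ is bounded above.
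\end{mainq}

Part (iv) comes from a localization sequence that is exact at every height.
Put $N=(p^n-1)/(p-1)$ and
\[
A_n=\tau_{\geq0}\End_{E(n)}\Bigl(\bigvee_{i=0}^{N-1}\Sigma^{(2p-2)i}E(n)\Bigr).
\]

\begin{maind}
For every $n\geq1$ there is a cofiber sequence
\[
\textstyle\bigvee_{i=0}^{N-1}K(\Zp)\longrightarrow K(A_n)\longrightarrow K(E(n)).
\]
\end{maind}

For $n=1$, the ring $A_1$ is the connective Adams summand, and this is the
$p$-local sequence of \cite{BM}. The general case is a short application of
Barwick's theorem of the heart. Passing to connective covers of mapping
spectra is a device we take from \cite{BM2}.

We do not obtain explicit bounds in (i) or in the Lichtenbaum--Quillen
Theorem. We also do not treat the other $K(n)$-local rings covered by the
conjecture in \cite{AR08}, such as the $K(n)$-local sphere.

\section{The Main Argument}\label{secmain}

This section states four results that are proved in
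Sections~\ref{secsegal}--\ref{secdetect}. From them we derive the
Lichtenbaum--Quillen Theorem and parts (i)--(iii) of the Localization Theorem.
Part (iv) and the D\'evissage Theorem are proved in Section~\ref{secdev}.

We work with $\infty$-categories \cite{HA} and nonconnective $K$-theory. A
ring spectrum is an $E_1$-ring, and an algebra over an $E_2$-ring is an algebra
in its monoidal category of modules. We write $\Perf$ for compact modules,
$\bT$ for the circle group, and $MU$ for $p$-local complex cobordism. Put
$v_0=p$ and $I_m=(v_0,\dotsc,v_{m-1})$. For an $MU$-module $M$, the notation
$M/I_m$ means the iterated cofiber.

Fix $n\geq1$ and a map $R\to\Rb$ of $E_3$ $MU$-algebra forms of $BP\ang n$ and
$BP\ang{n-1}$, as constructed in \cite[\S2]{HW}. Choose the generator
$v_n\in MU_*$ so that it maps to zero in $\Rb_*$. Then $\Rb\simeq R/v_n$. Put
$E=R[v_n^{-1}]$.

More generally, let $\Lambda$ be a ring spectrum with commutative homotopy
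ring, let $x\in\pi_*\Lambda$, and let $\Lambda\to\bar\Lambda$ be a ring map
that identifies $\bar\Lambda$ with $\Lambda/x$. For a localizing invariant
$F$, let $D^F(\Lambda,x)$ be the total cofiber of
\[
F(\bar\Lambda)\longrightarrow F(\Lambda)\longrightarrow F(\Lambda[x^{-1}]).
\]
The category $\Tors(\Lambda,x)$ of compact $x$-power torsion modules is
generated by $\bar\Lambda$, and $F$ of it is the fiber of the second map
\cite[\S2]{ABG}. Therefore
\begin{equation}\label{eqdefect}
D^F(\Lambda,x)\simeq
\Sigma\operatorname{cofib}\bigl(F(\bar\Lambda)\to F(\Tors(\Lambda,x))\bigr).
\end{equation}
In this notation $D_n=D^K(R,v_n)$. We use the following two theorems
repeatedly.

\begin{thm}[{\cite[Theorem B, its corollary, and Theorem G]{HW}}]\label{thmhw}
Let $j\geq0$, let $\Lambda$ be an $E_3$ $MU$-algebra form of $BP\ang j$, and
let $V$ have type $j+2$. Then $V\sma K(\Lambda)$, $V\sma K(\Lambda\phat)$, and
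$V\sma TR(\Lambda)$ are bounded above.
\end{thm}

\begin{thm}[Purity \cite{LMMT,CMNN}]\label{thmpurity}
Let $m\geq1$. A map of ring spectra that is both a $T(m-1)$-equivalence and a
$T(m)$-equivalence induces a $T(m)$-equivalence on $K$-theory.
\end{thm}

We also need two elementary lemmas.

\begin{lem}\label{lembounded}
Suppose that $V\sma X$ is bounded above for some $V$ of type $m+1$.
\begin{enumerate}
\item[(a)] The same holds for every $V$ of type at least $m+1$.
\item[(b)] If $T(m)\sma X\simeq*$, the same holds for every $V$ of type $m$.
\item[(c)] The fiber of $X_{(p)}\to L^f_mX$ is bounded above.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is the thick subcategory theorem \cite{HS}. For (b), let $v$ be a
$v_m$-self map of a type $m$ complex $W$. Since $(W/v)\sma X$ is bounded above,
$v$ and all its powers are injective on $W_iX$ for $i\gg0$. Every element of
$W_*X$ is killed by a power of $v$, so these groups vanish. For (c), the fiber
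$Y$ satisfies $V\sma Y\simeq V\sma X$ and is $T(j)$-acyclic for $j\leq m$.
Apply (b) to $Y$ for $j=m,m-1,\dotsc,0$.
\end{proof}

\begin{lem}\label{lemdetect}
Let $y\in\pi_*X$. Suppose that for every $a\geq0$ there are an $MU$-module $M$
and a map of spectra $g\colon X\to M$ with $v_m^ag(y)\neq0$ in $\pi_*(M/I_m)$.
Then $K(m)_*X\neq0$.
\end{lem}

\begin{proof}
The spectrum $v_m^{-1}MU/I_m$ has the Bousfield class of $K(m)$
\cite[2.1]{Ravenel}. So if $K(m)_*X=0$, then some $v_m^a$ kills $1\sma y$ in
$(MU/I_m)_*X$. Any $g$ induces an $MU$-module map $(MU/I_m)\sma X\to M/I_m$
that takes $1\sma y$ to $g(y)$, a contradiction.
\end{proof}

Call a commutative $\Zp$-algebra $A_0$ \emph{admissible} if it is
$p$-torsion free, excellent, and regular of finite Krull dimension, and
$A_0/p$ is finite over its subring of $p$th powers. The examples we need are
$\Zp[w_1,\dotsc,w_{n-1}]$, its $p$-completion, and
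$W(k)[[w_1,\dotsc,w_{n-1}]]$ for $k$ perfect. Say that a connective ring
spectrum $A$ \emph{satisfies the Segal conjecture mod $V$} if the map
\[
V\sma\varphi\colon V\sma THH(A)\longrightarrow V\sma THH(A)^{tC_p}
\]
induced by the cyclotomic Frobenius has bounded above fiber. By a theorem of
Mathew \cite[Corollary 1.5]{Mathew}, an admissible ring satisfies the Segal
conjecture mod $S/p$, and hence mod every $V$ of positive type. The next two
theorems are proved in Section~\ref{secsegal}.

\begin{thm}\label{thmsegal}
Let $A$ be an $MU$-algebra whose homotopy ring is a commutative polynomial ring
$A_0[u]$, with $|u|=2$ and $A_0$ admissible. Suppose that $v_n$ maps to a unit
multiple of $u^{p^n-1}$. Then $A$ satisfies the Segal conjecture mod every $V$
of type at least $n+1$.
\end{thm}

\begin{thm}\label{thmtc}
Let $V$ have type $n+2$, and let $A$ be a connective $R$-algebra that satisfies
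the Segal conjecture mod $V$. Then $V\sma TC(A)$ is bounded above.
\end{thm}

Theorem~\ref{thmtc} is a form of a criterion of Mathew, recorded in
\cite[\S3.3]{HW}. We include a proof for the reader's convenience.

\begin{proof}[Proof of the Lichtenbaum--Quillen Theorem]
Let $V$ have type $n+2$. By Lemma~\ref{lembounded}(c), we must show that
$V\sma K(\Lambda)$ is bounded above.

Consider first a ring spectrum $\tilde E$ with $\pi_*\tilde E=A_0[u^{\pm1}]$,
where $|u|=2$ and $A_0$ is one of the three examples above. Let
$A=\tau_{\geq0}\tilde E$. D\'evissage \cite{BM,BL}, or Theorem~\ref{thmheart}
below with $q=2$, gives a cofiber sequence
\[
K(A_0)\longrightarrow K(A)\longrightarrow K(\tilde E).
\]
The ring $A_0$ is an $R$-algebra via $R\to\Zp$, so $V\sma TC(A_0)$ is bounded
above by Theorem~\ref{thmtc}. The spectrum $V\sma K(A_0)$ is also bounded
above. In the polynomial case this follows from $K(A_0)\simeq K(\Zp)$ and
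Theorem~\ref{thmhw} with $j=0$. In the other two cases $A_0$ is $p$-complete,
and $K(A_0)/p\to TC(A_0)/p$ is an equivalence in high degrees
\cite[Theorem C]{CMM}. Finally, the maps $K(A)\to K(A_0)$ and
$TC(A)\to TC(A_0)$ have $p$-adically equivalent fibers \cite{DGM}. We conclude:
\begin{equation}\label{eqreduce}
\text{if $V\sma TC(A)$ is bounded above, then so is $V\sma K(\tilde E)$.}
\end{equation}
By Theorems~\ref{thmsegal} and~\ref{thmtc}, the hypothesis of \eqref{eqreduce}
holds whenever $\tilde E$ is an $R$-algebra in which $v_n$ is a unit.

Now let $\Lambda$ be $E$ or $E\phat$. We adjoin a root of $v_n$, following
\cite[\S\S3--4]{ABM}. Since $\Lambda$ is an even $E_2$-ring, there are maps of
$E_2$-rings $\Lambda\leftarrow S[y]\to S[u]$ taking $y$ to $v_n$ and to
$u^{p^n-1}$, where $S[y]$ and $S[u]$ are free as $E_1$-rings. Then
$\tilde E=\Lambda\sma_{S[y]}S[u]$ is a $\Lambda$-algebra. Its homotopy ring is
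$A_0[u^{\pm1}]$, where $A_0$ is the polynomial $\Zp$-algebra on the classes
$v_iu^{1-p^i}$ for $0<i<n$, or the $p$-completion of this algebra. Hence
$V\sma K(\tilde E)$ is bounded above. As a $\Lambda$-module, $\tilde E$ is a
wedge of $p^n-1$ even suspensions of $\Lambda$. Extension followed by
restriction of scalars is therefore multiplication by $p^n-1$ on $K(\Lambda)$,
and so $V\sma K(\Lambda)$ is a retract of $V\sma K(\tilde E)$.

Finally, let $\Lambda=\tilde E$ be a Morava $E$-theory over $k$. If $k$ is
algebraically closed, all height $n$ formal groups over $k$ are isomorphic. By
\cite[Proposition 8.3]{ABM}, $\tilde E$ is then the underlying ring spectrum of
an $E_3$-ring that receives an $E_3$ map from the Hahn--Wilson form of
$BP\ang n$, with $v_n$ mapping to a unit. So \eqref{eqreduce} applies. If $k$
is finite, the hypothesis of \eqref{eqreduce} descends from $\bar k$ by
Lemma~\ref{lemfinite} below.
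\end{proof}

\begin{proof}[Proof of the ``if'' statements in (i) and (ii)]
For $V$ of type $n+2$, Theorem~\ref{thmhw} and the Lichtenbaum--Quillen Theorem
show that $V\sma D$ is bounded above. The map $R\to E$ is a $T(n)$- and
$T(n+1)$-equivalence, and $\Rb$ is $T(n)$- and $T(n+1)$-acyclic. The same is
true after $p$-completion. Purity gives $T(n+1)\sma D\simeq*$. By
Lemma~\ref{lembounded}, $V\sma D$ is bounded above for every $V$ of type $m>n$.
Since $K(m)$ annihilates bounded above spectra for $m\geq1$, it follows that
$K(m)_*D=0$.
\end{proof}

We turn to the negative statements, and assume for the rest of this section
that $n\geq2$. Let $c$ be the least integer with $c(p^{n-1}-1)>p^n-1$, and put
\[
e=c(p^{n-1}-1)-(p^n-1),\qquad\zeta=v_{n-1}^cv_n^{-1}\in\pi_{2e}E.
\]
Then $1\leq e<p^{n-1}$. Let $S[z]$ be the free ring spectrum on a class $z$ of
degree $2e$. Write $\Lambda[z]=\Lambda\sma S[z]$, and write
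$\tilde F(\Lambda[z])$ for the cofiber of $F(\Lambda)\to F(\Lambda[z])$. For
$i\geq1$, the map $BGL_1\Lambda\to\Omega^\infty K(\Lambda)$ induces a natural
homomorphism
\[
\pi_i\Lambda\longrightarrow K_{i+1}(\Lambda),\qquad a\longmapsto\{a\}.
\]
Classes of this kind were also used in \cite{ABG}. Let $B=L_{K(n-1)}\Rb$. This
is an $E_3$ $MU$-algebra, and $B_*$ is the $I_{n-1}$-adic completion of
$v_{n-1}^{-1}\Rb_*$. The following theorems are proved in
Sections~\ref{secresidue} and~\ref{secdetect}, respectively.

\begin{thm}\label{thmresidue}
There is a map $\theta\colon D^F(R,v_n)\to\tilde F(B[z])$, natural in the
localizing invariant $F$. For $F=K$ it is a $T(n)$-equivalence, and it takes
the image of $\{\zeta\}$ to $\{z\}$.
\end{thm}

\begin{thm}\label{thmdetect}
\begin{enumerate}
\item[(a)] There is a map $\widetilde{THH}(B[z])\to\Sigma^{2e+1}B$ that takes
the trace of $\{z\}$ to a unit of $\pi_0B$.
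\item[(b)] $K(n)_*\tilde K(\Rb[z])\neq0$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of (iii) and of the ``only if'' statements in (i) and (ii)]
Since $n-1\geq1$, completion at $p$ is a $T(n-1)$- and $T(n)$-equivalence. So
is $\Rb[z]\to B[z]$. By purity and Theorem~\ref{thmresidue}, all maps in
\[
D'_n\longleftarrow D_n\xrightarrow{\ \theta\ }\tilde K(B[z])\longleftarrow\tilde K(\Rb[z])
\]
are $T(n)$-equivalences. This proves (iii). With Theorem~\ref{thmdetect}(b), it
also proves that $K(n)_*D\neq0$.

Now let $m<n$. The $p$-completion of $THH(\Lambda)$ depends only on
$\Lambda\phat$, and $B$ is $p$-complete. The trace, the map $\theta$, and
Theorem~\ref{thmdetect}(a) therefore give maps
\[
D_n\longrightarrow D_n'\longrightarrow D^{THH}(R,v_n)\phat\longrightarrow\Sigma^{2e+1}B,
\]
whose composite takes the image of $\{\zeta\}$ to a unit. The element $v_m$ is
not nilpotent in $\pi_*(B/I_m)=B_*/I_m$. By Lemma~\ref{lemdetect},
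$K(m)_*D\neq0$.

Lastly, suppose $V\sma D$ were bounded above for some $V$ of type $m\leq n$.
The same would hold for a complex of type $n$, by the thick subcategory
theorem. This contradicts $K(n)_*D\neq0$.
\end{proof}

\section{Filtered Modules and the Proof of the D\'evissage Theorem}\label{secdev}

Let $q$ be a positive even integer. Let $\Lambda$ be a ring spectrum whose
homotopy ring $\Lambda_*$ is commutative, Noetherian, and concentrated in
degrees divisible by $q$. Assume that every finitely generated graded
$\Lambda_*$-module has a finite projective resolution. In this section, graded
modules are concentrated in degrees divisible by $q$.

Let $\Fil\Lambda$ be the filtered ring with
$\Fil^w\Lambda=\tau_{\geq qw}\Lambda$ for $w\in\bZ$, and let $\gr\Lambda$ be
its associated graded ring. Write $\aC\Lambda$ for the category of compact
filtered $\Fil\Lambda$-modules and $\aG\Lambda$ for the category of compact
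graded $\gr\Lambda$-modules. The category $\aC\Lambda$ is generated by the free
modules $P_i$, $i\in\bZ$, with $\Fil^wP_i=\tau_{\geq qw}\Sigma^{qi}\Lambda$.
The spectrum of maps from $P_i$ to $M$ is $\Sigma^{-qi}\Fil^iM$. In particular,
\begin{equation}\label{eqmaps}
\aC\Lambda(P_i,P_j)\simeq\tau_{\geq0}\Sigma^{q(j-i)}\Lambda,\qquad
\aG\Lambda(\gr P_i,\gr P_j)\simeq H\Lambda_{q(i-j)}.
\end{equation}
Regarding a graded module as a filtered module with zero structure maps gives
a functor $\aG\Lambda\to\aC\Lambda$. Taking the colimit of the filtration gives
a functor $\aC\Lambda\to\Perf(\Lambda)$.

\begin{thm}\label{thmheart}
These functors induce a cofiber sequence
\[
K(\aG\Lambda)\longrightarrow K(\aC\Lambda)\longrightarrow K(\Lambda),
\]
and $K(\aG\Lambda)$ is the $K$-theory of the abelian category of finitely
generated graded $\Lambda_*$-modules.
\end{thm}

\begin{proof}
The colimit functor on all filtered modules is the localization that inverts
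the structure map $\tau$ of the filtration. Its kernel is generated by the
compact objects $P_i/\tau$. So the fiber of $K(\aC\Lambda)\to K(\Lambda)$ is the
$K$-theory of the thick subcategory $\aC'$ that these objects generate.

Call a filtered module connective if $\Fil^wM$ is $qw$-connective for all $w$.
This defines a $t$-structure whose heart is the category of graded
$\Lambda_*$-modules, and the $P_i/\tau$ are the free modules of rank one in the
heart. By the hypotheses on $\Lambda_*$, the category $\aC'$ consists of the
bounded objects with finitely generated homotopy objects. The same description
applies to $\aG\Lambda$. Thus $\aG\Lambda\to\aC'$ is a $t$-exact functor
between categories with bounded $t$-structures, and it is an equivalence on
their Noetherian hearts. The theorem of the heart \cite{Barwick,AGH} identifies
the $K$-theory of each with that of the heart.
\end{proof}

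Now take $q=2p-2$, so that $|v_n|=qN$. The filtered and graded rings of $\Rb$
and $E$ arise from those of $R$ by killing and by inverting $v_n$. Restriction
and extension of scalars therefore give sequences
$\aG\Rb\to\aG R\to\aG E$ and $\aC\Rb\to\aC R\to\aC E$. They are compatible with
the functors of Theorem~\ref{thmheart} and with $\gr\colon\aC\to\aG$. Quillen's
localization and d\'evissage theorems \cite[\S5]{Quillen}, applied to the
hearts, show that
\begin{equation}\label{eqquillen}
K(\aG\Rb)\longrightarrow K(\aG R)\longrightarrow K(\aG E)
\end{equation}
is a cofiber sequence.

\begin{proof}[Proof of the D\'evissage Theorem]
In $\aC E$ we have $P_{i+N}\simeq P_i$, so $P_0\vee\dotsb\vee P_{N-1}$ is a
generator. Its endomorphism ring is $A_n$ by \eqref{eqmaps}, and hence
$K(\aC E)\simeq K(A_n)$. By \cite[\S6, Theorem 6]{Quillen}, the spectra
$K(\aG\Rb)$ and $K(\aG R)$ are both $\bigvee_{i\in\bZ}K(\Zp)$, indexed by the
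degree of a free generator. The resolution of $\Rb_*$ by multiplication by
$v_n$ identifies the first map of \eqref{eqquillen} with $1-s^N$, where $s$
shifts the index. Thus $K(\aG E)$ is a wedge of $N$ copies of $K(\Zp)$. Apply
Theorem~\ref{thmheart} to $E$.
\end{proof}

For part (iv), we recall Waldhausen's calculation of the first relative
$K$-group \cite[1.2]{Wald}. Let $A\to A'$ be a map of connective ring spectra
whose fiber $J$ is $j$-connective, with $j\geq1$. Then the fiber of
$K(A)\to K(A')$ is $(j+1)$-connective, and $a\mapsto\{a\}$ induces an
isomorphism
\begin{equation}\label{eqwald}
\pi_jJ/[\pi_0A,\pi_jJ]\cong K_{j+1}(A,J).
\end{equation}

\begin{proof}[Proof of part (iv) of the Localization Theorem]
Let $K^{\mathrm{rel}}(\Lambda)$ be the fiber of
$\gr\colon K(\aC\Lambda)\to K(\aG\Lambda)$. The total cofiber of
\eqref{eqquillen} is trivial. By Theorem~\ref{thmheart}, $D_n$ is therefore the
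total cofiber of $K(\aC\Rb)\to K(\aC R)\to K(\aC E)$, and hence also of
\[
K^{\mathrm{rel}}(\Rb)\longrightarrow K^{\mathrm{rel}}(R)\longrightarrow K^{\mathrm{rel}}(E).
\]
By \eqref{eqmaps}, $K^{\mathrm{rel}}(\Lambda)$ is the colimit over $r$ of the
relative $K$-theory of the map from the connective ring
$\End(P_{-r}\vee\dotsb\vee P_r)$ to its $\pi_0$. By \eqref{eqwald}, it is
$(q+1)$-connective, and its first homotopy group is the quotient of
$\bigoplus_{i\in\bZ}\Lambda_q$ by the relations
\[
(i,ab)\sim(i+|a|/q,\,ab)\qquad\text{for }a,b\in\Lambda_*\text{ with }|a|+|b|=q.
\]
It suffices to impose these for monomials $a$ and $b$. Fix a monomial of degree
$q$. We may take for $a$ any variable that occurs in it, and the integers
$|a|/q$ so obtained generate $\bZ$. All copies of the monomial are therefore
identified, and $\pi_{q+1}K^{\mathrm{rel}}(\Lambda)\cong\Lambda_q$, compatibly
with $R\to E$.

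It follows that $D_n$ is $(q+1)$-connective with $\pi_{q+1}D_n\cong E_q/R_q$.
This module is free on the monomials of degree $q$ in which $v_n$ has negative
exponent. For $n\geq2$ these include $v_1^{1+bN}v_n^{-b}$ for all $b\geq1$.
\end{proof}

\section{The Segal Conjecture and the Proof of
Theorems~\ref{thmsegal} and~\ref{thmtc}}\label{secsegal}

We begin by recalling the $THH$ of a free ring spectrum $S[z]$ on a class of
degree $2e$. Here $e\geq1$ is arbitrary. Let $\rho_w$ be the complex regular
representation of $C_w$. The cyclic bar construction splits by weight:
\[
THH(S[z])\simeq\bigvee_{w\geq0}Y_w,\qquad Y_0=S,\qquad
Y_w=\Sigma^\infty\bT_+\sma_{C_w}S^{e\rho_w}\quad(w\geq1).
\]
The Frobenius $\varphi\colon Y_w\to Y_{pw}^{tC_p}$ is induced by the
identification of the space defining $Y_w$ with the $C_p$-fixed points of the
space defining $Y_{pw}$; see \cite[\S7]{HM} and \cite[\S IV.3]{NS}.

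\begin{lem}\label{lemfree}
Let $M$ be a spectrum with $C_p$-action. Then $(M\sma Y_w)^{tC_p}\simeq*$ if
$p\nmid w$, and $\varphi$ induces an equivalence
$M^{tC_p}\sma Y_w\to(M\sma Y_{pw})^{tC_p}$ for all $w$.
\end{lem}

\begin{proof}
Each $Y_w$ comes from a finite $C_p$-complex, which is obtained from its fixed
points by attaching finitely many free cells. Free cells do not affect the Tate
construction. If $p\nmid w$, the base point is the only fixed point.
\end{proof}

The next proof follows the filtration method of \cite[\S4]{HW}. We use the
Postnikov filtration in place of the Adams filtration, and we use the
$MU$-module structure to pass to finite complexes at the end.

\begin{proof}[Proof of Theorem~\ref{thmsegal}]
Filter $A$ and $MU$ by $\Fil^w=\tau_{\geq2w}$. Then $\Fil A$ is an algebra over
the commutative filtered ring $\Fil MU$. Its $THH$ is a filtered cyclotomic
spectrum $X^*$ with $X^0=THH(A)$, whose associated graded is $THH(\gr A)$
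\cite[Appendix A]{AMMN}. The Frobenius consists of maps
\[
\varphi\colon X^w\longrightarrow(X^{pw})^{tC_p}.
\]
Because $THH$ is symmetric monoidal, these form a map of filtered modules over
$THH(\Fil MU)$, and hence over $\Fil MU$. Let $C^*$ be its cofiber. Since $X^w$
is $2w$-connective, both $X^w$ and $(X^{pw})_{hC_p}$ have trivial inverse limit
as $w\to\infty$. Homotopy fixed points commute with limits, so
$\lim_wC^w\simeq*$.

Next we identify $\gr C^*$. The graded spectra whose weight $w$ part is
concentrated in degree $2w$ form the heart of a $t$-structure compatible with
the smash product. This heart is the symmetric monoidal category of graded
abelian groups. Consequently $G=\gr A$ is a graded $E_\infty$-algebra over
$\gr MU$, and $v_n$ acts on $THH(G)$ as a unit multiple of $u^{p^n-1}$. As a
graded $A_0$-algebra, $G$ is $HA_0\sma S[u]$, so
$THH(G)_w\simeq THH(A_0)\sma Y_w$ with $e=1$.

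By the first assertion of Lemma~\ref{lemfree}, the projection
$X^{pw}/X^{pw+p}\to THH(G)_{pw}$ is an equivalence on Tate constructions. So
$\gr^wC^*$ is the cofiber of $\varphi\colon THH(G)_w\to(THH(G)_{pw})^{tC_p}$. By
the second assertion, the map of graded $THH(G)$-algebras
\[
THH(A_0)^{tC_p}\sma_{THH(A_0)}THH(G)\longrightarrow(THH(G)_{p*})^{tC_p}
\]
is an equivalence. Writing $C_0$ for the cofiber of the Frobenius of
$THH(A_0)$, we obtain an equivalence of $THH(G)$-modules
\[
\gr C^*\simeq C_0\sma_{THH(A_0)}THH(G).
\]
Now $THH(S[u];S)\simeq S\sma_{S[u]}S\simeq S\vee S^3$, and so
\[
THH(G)/u\simeq THH(G;A_0)\simeq THH(A_0)\vee\Sigma^3THH(A_0).
\]
Therefore $\gr C^*/(p,u)\simeq C_0/p\vee\Sigma^3C_0/p$, which is bounded above
because $A_0$ is admissible. It follows that $\gr C^*/(p,v_n)$ is bounded
above, with one bound for all weights. Extensions and limits preserve such a
bound, and the filtration is complete. Hence $C^0/(p,v_n)$ is bounded above.

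If $V$ has type at least $n+1$, then $p$ and $v_n$ act nilpotently on the
compact $MU$-module $V\sma MU$. This module is thus a retract of
$(V\sma MU)/(p^a,v_n^b)$ for some $a$ and $b$, and so it lies in the thick
subcategory generated by $MU/(p,v_n)$. Hence
$V\sma C^0\simeq(V\sma MU)\sma_{MU}C^0$ is bounded above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmtc}]
Let $\lambda$ be the standard complex representation of $\bT$, and let
$\alpha\colon S^0\to S^\lambda$ be the inclusion. Call a spectrum $Z$ with
$\bT$-action \emph{nilpotent} if $\alpha^k\colon Z\to S^{k\lambda}\sma Z$ is
equivariantly null for some $k$. The nilpotent spectra are closed under
extensions, retracts, and smash products with arbitrary spectra with
$\bT$-action. We regard $Z^{tC_p}$ as a spectrum with action of
$\bT\cong\bT/C_p$.

We first show that $V\sma THH(R)^{tC_p}$ is nilpotent. Put $Z=V\sma TR(R)$.
There is an equivariant cofiber sequence \cite[\S3]{AN}
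\[
Z_{hC_p}\longrightarrow Z\longrightarrow V\sma THH(R).
\]
The Tate orbit lemma \cite[I.2.1]{NS} then gives
$Z^{tC_p}\simeq V\sma THH(R)^{tC_p}$. By Theorem~\ref{thmhw}, $Z$ has finitely
many nonzero homotopy groups, and they are killed by a power of $p$. So $Z$ is
a finite extension of suspensions of spectra $HM$ with trivial action, where
$M$ is an $\bF_p$-vector space. The Euler class of the standard representation
of $\bT/C_p$ is $pt=0$ in $H^2(B\bT;\bF_p)$. Thus $\alpha$ is null on every
module over $H\bF_p^{hC_p}$, and in particular on $HM^{tC_p}$. Hence
$Z^{tC_p}$ is nilpotent.

Since $A$ is an $R$-algebra, there is a ring map $R\sma A\to A$ that restricts
to the identity on $A$. It induces an equivariant unital pairing
$THH(R)^{tC_p}\sma THH(A)^{tC_p}\to THH(A)^{tC_p}$. Put $X=V\sma THH(A)$. Then
$X^{tC_p}$ is a retract of $V\sma THH(R)^{tC_p}\sma THH(A)^{tC_p}$, and so
$\alpha^k$ is null on $X^{tC_p}$ for some $k$.

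By \cite[\S II.4]{NS}, $V\sma TC(A)$ is the fiber of
\[
\varphi^{h\bT}-\can\colon X^{h\bT}\longrightarrow(X^{tC_p})^{h\bT}.
\]
By hypothesis, the fiber of $\varphi\colon X\to X^{tC_p}$ is bounded above. So
for $i\gg0$ the map $\varphi^{h\bT}$ is an isomorphism on $\pi_i$, and so is
\[
(S^{k\lambda}\sma X)^{h\bT}\longrightarrow(S^{k\lambda}\sma X^{tC_p})^{h\bT}.
\]
Since $\alpha^k$ is null on $X^{tC_p}$, it follows that $\alpha^k$ annihilates
$\pi_iX^{h\bT}$ for $i\gg0$. But $\alpha^k\colon X\to S^{k\lambda}\sma X$ is an
equivalence on $C_p$-Tate constructions, so $\can$ factors through $\alpha^k$.
In high degrees, then, $\can$ is zero on homotopy and $\varphi^{h\bT}-\can$ is
an isomorphism.
\end{proof}

It remains to descend to finite fields.

\begin{lem}\label{lemfinite}
Let $A$ be the connective cover of a Morava $E$-theory over a finite field $k$,
and let $A'$ be that of the corresponding theory over $\bar k$. After
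$p$-completion there is a fiber sequence $TC(A)\to TC(A')\to TC(A')$.
\end{lem}

\begin{proof}
Write $A_0=W(k)[[w_1,\dotsc,w_{n-1}]]$ and
$A_0'=W(\bar k)[[w_1,\dotsc,w_{n-1}]]$. Then $A'$ is flat over $A$, and
$A_0/p\to A_0'/p$ is relatively perfect. So the cotangent complex of
$A_0\to A_0'$ vanishes mod $p$, and $A_0'\to HH(A_0'/A_0)$ is a mod $p$
equivalence. This map is the base change of
\[
THH(A)\sma_AA'\longrightarrow THH(A')
\]
along $THH(A)\to\pi_0THH(A)=A_0$. Both sides are connective, so the displayed
map is also a mod $p$ equivalence.

The Frobenius $\sigma\in\operatorname{Gal}(\bar k/k)$ acts on $A'$ as an
$E_\infty$ $A$-algebra automorphism. On homotopy, $\sigma-1$ is surjective with
kernel $\pi_*A$. So $A$ is the fiber of $\sigma-1$ on $A'$. It follows that the
cyclotomic map from $THH(A)$ to the fiber of $\sigma-1$ on $THH(A')$ is a mod
$p$ equivalence. Now apply $TC$.
\end{proof}

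\section{The Residue Map and the Proof of Theorem~\ref{thmresidue}}\label{secresidue}

From now on $n\geq2$. Let $d=|v_n|$, and let $S[x]$ be the free ring spectrum
on a class $x$ of degree $d$. Put $B[x]=B\sma S[x]$ and
$B[[x]]=\lim_jB\sma S[x]/x^j$. We will show that $R\to B$ lifts to $B[[x]]$,
with $v_n$ becoming a coordinate. The defect of a polynomial ring is then given
by Bass's fundamental theorem.

Put $\Lambda=v_{n-1}^{-1}R$, and let $L$ be the fiber of the multiplication
$\Lambda\sma\Lambda\to\Lambda$. For a $\Lambda$-bimodule $M$, the spectrum of
derivations $\Der(\Lambda,M)$ is the spectrum of bimodule maps $L\to M$
\cite[7.3.5.1]{HA}. We make $B$ a bimodule through the ring map $\Lambda\to B$.

\begin{lem}\label{lemder}
The homotopy of $\Der(\Lambda,B)$ is concentrated in even degrees. There is a
derivation $\Lambda\to\Sigma^dB$ that takes $v_n$ to the generator $1$.
\end{lem}

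\begin{proof}
Write $I=I_{n-1}$, $\Gamma=\pi_*(\Lambda\sma\Lambda^{\mathrm{op}})$, and
$J=\pi_*L=\ker(\Gamma\to\Lambda_*)$. Let $\delta=v_n\sma1-1\sma v_n\in J$ and
$P=\Lambda_*/I=\bF_p[v_{n-1}^{\pm1},v_n]$.

The ring $\Lambda_*$ is Landweber exact. So
$\Gamma=\Lambda_*\otimes_{MU_*}MU_*MU\otimes_{MU_*}\Lambda_*$ is even and flat
over $\Lambda_*$. The quotient $\Gamma/I$ classifies strict isomorphisms
between two formal group laws of height exactly $n-1$, each pulled back from
$P$. A strict isomorphism preserves $v_{n-1}$. By Lazard's theorem on the
isomorphisms of such formal groups \cite[\S5]{Goerss}, $\Gamma/I$ is a filtered
colimit of \'etale algebras over the polynomial ring $P[\delta]$. Thus $\delta$
is not a zero divisor in $\Gamma/I$, and $\Gamma/(I,\delta)$ is a filtered
colimit of \'etale $P$-algebras. The augmentation $\Gamma/(I,\delta)\to P$ is
then a filtered colimit of localizations at idempotents. The generators of $I$
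form a regular sequence on both $\Gamma$ and $\Lambda_*$. So for any $P$-module
$M$,
\[
\Ext_\Gamma^*(\Lambda_*,M)\cong\Ext^*_{\Gamma/I}(P,M)
\cong\Ext^*_{\Gamma/I}(\Gamma/(I,\delta),M)\cong\Ext^*_{P[\delta]}(P,M).
\]
Consequently $\Ext^s_\Gamma(J,M)=0$ for $s\geq1$, and evaluation at $\delta$ is
an isomorphism $\Hom_\Gamma(J,M)\cong M$, up to a shift in degree.

We have $B_*=\lim_jB_*/I^j$, and the layers of this tower are $P$-modules. By
induction, $\Ext^s_\Gamma(J,B_*/I^j)=0$ for $s\geq1$, and the tower
$\Hom_\Gamma(J,B_*/I^j)$ has surjective structure maps. Hence
$\Ext_\Gamma^s(J,B_*)=0$ for $s\geq1$. The universal coefficient spectral
sequence \cite[IV.4.1]{EKMM} collapses to an isomorphism
\[
\pi_*\Der(\Lambda,B)\cong\Hom_\Gamma(J,B_*),
\]
and the right side is even. It surjects onto $\Hom_\Gamma(J,B_*/I)$, so some
homomorphism takes $\delta$ to an element congruent to $1$ modulo $I$. That
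element is a unit, and we divide by it.
\end{proof}

\begin{prop}\label{proplift}
The ring map $R\to\Rb\to B$ lifts to a ring map $f\colon R\to B[[x]]$ with
$f(v_n)\equiv x\pmod{x^2}$.
\end{prop}

\begin{proof}
For $j\geq1$, the map $S[x]/x^{j+1}\to S[x]/x^j$ is a square-zero extension by
$S^{jd}$. To see this, give $x$ weight one. The relative cotangent complex of
the map vanishes in weights below $j$ and is $S^{jd+1}$ in weight $j$. Its
quotient by the weights above $j$ provides the classifying derivation. Hence
$B[x]/x^{j+1}\to B[x]/x^j$ is a square-zero extension by the $B$-bimodule
$\Sigma^{jd}B$, and for $j=1$ it is the trivial one.

The derivation in Lemma~\ref{lemder} gives a lift $\Lambda\to B[x]/x^2$ that
takes $v_n$ to $x$. The obstructions to lifting further lie in the groups
$\pi_{-1}\Der(\Lambda,\Sigma^{jd}B)$, which vanish. Pass to the limit and
restrict to $R$.
\end{proof}

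The next lemma is Bass's fundamental theorem for a variable of even degree. We
recall the usual proof. The ring $B[x^{-1}]\subset B[x^{\pm1}]$ is the free
$B$-algebra on a class of degree $-d$.

\begin{lem}\label{lembass}
The composite $F(B[x^{-1}])\to F(B[x^{\pm1}])\to D^F(B[x],x)$ induces an
equivalence $\tilde F(B[x^{-1}])\simeq D^F(B[x],x)$.
\end{lem}

\begin{proof}
Form the fiber product of the module categories of $B[x]$ and $B[x^{-1}]$ over
that of $B[x^{\pm1}]$, and let $\aP$ be its category of compact objects. It
contains $O=(B[x],B[x^{-1}])$ and $O'=(xB[x],B[x^{-1}])$. The cofiber of
$O'\to O$ is $(B,0)$. The projection to $B[x^{-1}]$-modules is a localization
whose kernel is generated by $(B,0)$. So $O$ and $O'$ generate $\aP$, and
\[
\Tors(B[x],x)\longrightarrow\aP\longrightarrow\Perf(B[x^{-1}])
\]
is an exact sequence. By \eqref{eqdefect}, the projection to $B[x]$-modules
identifies the total cofiber of $F(B)\to F(\aP)\to F(B[x^{-1}])$ with
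$D^F(B[x],x)$.

Both $O$ and $O'$ have endomorphism ring $B$, and the spectrum of maps from $O$
to $O'$ is trivial. By additivity, $F(\aP)\simeq F(B)\vee F(B)$, and the map
$F(B)\to F(\aP)$ is $(1,-1)$. Its cofiber is $F(B)$, which maps to
$F(B[x^{-1}])$ by the unit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmresidue}]
The element $f(v_n)$ is a unit multiple of $x$. So $f$ extends to a ring map
$E\to B[[x]][x^{-1}]$, and $B[[x]]\sma_R\Rb\to B$ is an equivalence. Base
change along $f$ therefore commutes with the two restriction functors, and
gives a map $D^F(R,v_n)\to D^F(B[[x]],x)$. The functor
$\Tors(B[x],x)\to\Tors(B[[x]],x)$ is an equivalence, since it preserves the
generator $B$ and its endomorphism ring. Since $v_{n-1}$ is a unit in $B$, the
$B$-algebra map $B[z]\to B[x^{-1}]$ given by $z\mapsto v_{n-1}^cx^{-1}$ is an
equivalence. Using Lemma~\ref{lembass}, define $\theta$ to be the composite
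\[
D^F(R,v_n)\longrightarrow D^F(B[[x]],x)\simeq D^F(B[x],x)\simeq\tilde F(B[z]).
\]

We have $f(\zeta)=v_{n-1}^cx^{-1}+r$ for some $r\in\pi_{2e}B[[x]]$. The class
$\{r\}$ comes from $K(B[[x]])$, so it vanishes in the defect. Hence $\theta$
takes the image of $\{\zeta\}$ to $\{z\}$.

Finally, $\Tors(R,v_n)\to\Tors(B[[x]],x)$ is induced by the ring map
$\End_R(\Rb)\to\End_{B[[x]]}(B)$. As a map of spectra, this is the fiber of
multiplication by $v_n$ on the map $\Rb\to B$. Like $\Rb\to B$, it is thus a
$T(n-1)$- and $T(n)$-equivalence. By purity and \eqref{eqdefect}, $\theta$ is a
$T(n)$-equivalence for $F=K$.
\end{proof}

\section{The Proof of Theorem~\ref{thmdetect}}\label{secdetect}

In this section all spectra are implicitly $p$-completed. The plan is to detect
$v_n^a\{z\}$ in weight $p^k$, where $k$ grows with $a$. This comes down to an
estimate on $p$-series. Mathew \cite[\S3]{Mathew} used estimates in the
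opposite direction to prove a vanishing theorem at height one.

The cyclotomic trace and the weight splitting of Section~\ref{secsegal} give
maps $\tilde K(S[z])\to Y_w^{h\bT}$ for $w\geq1$. Let
$\xi_w\in\pi_{2e+1}Y_w^{h\bT}$ be the image of $\{z\}$.

\begin{lem}\label{lemgen}
If $w$ is a power of $p$, then $\pi_{2e+1}Y_w^{h\bT}$ is a free
$\bZ_p$-module on $\xi_w$.
\end{lem}

\begin{proof}
By \eqref{eqwald} and \cite{DGM}, the class $\{z\}$ generates the first
homotopy group $\pi_{2e+1}\cong\bZ_p$ of
$\tilde K(S[z])\simeq TC(\bigvee_{w\geq1}Y_w)$. Filter this cyclotomic spectrum
by weight. The filtration is complete because $Y_w$ is $2ew$-connective. The
layers have trivial Frobenius, so their $TC$ is $\Sigma(Y_w)_{h\bT}$, which is
$(2ew+1)$-connective. The projection to
$\Sigma(Y_1)_{h\bT}\simeq Y_1^{h\bT}\simeq S^{2e+1}$ is therefore an
isomorphism on $\pi_{2e+1}$. This proves the case $w=1$.

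Since the $\xi_w$ come from $TC$, they satisfy
$\varphi(\xi_w)=\can(\xi_{pw})$ in $\pi_{2e+1}Y_{pw}^{t\bT}$. The map
$\varphi\colon Y_w^{h\bT}\to Y_{pw}^{t\bT}$ is an equivalence, by
Lemma~\ref{lemfree} and the classical Segal conjecture $S\simeq S^{tC_p}$. The
map $\can\colon Y_{pw}^{h\bT}\to Y_{pw}^{t\bT}$ has $(2epw+1)$-connective
fiber, so it is an isomorphism on $\pi_{2e+1}$. The lemma follows by induction.
\end{proof}

Let $\aH=THH(\Rb/MU)$. We use the following results of Hahn and Wilson
\cite[Theorems E and F]{HW}. The ring $\pi_*\aH$ is polynomial over $\Rb_*$ on
generators of even degree, one of which is a class $\mu=\sigma^2v_n$. There is
an isomorphism of $\Zp[v_1,\dotsc,v_{n-1}]$-algebras
\[
\pi_*\aH^{h\bT}\cong(\pi_*\aH)[[t]],
\]
under which the complex orientation corresponds to $t$ and $v_n$ corresponds to
$t\mu$.

\begin{proof}[Proof of Theorem~\ref{thmdetect}(a)]
The $\Rb$-module $\aH$ is free on a basis that contains $1$, so there is a map
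$\aH\to\Rb$ taking $1$ to $1$. We obtain a map
\[
THH(B)\longrightarrow L_{K(n-1)}THH(B)\simeq L_{K(n-1)}THH(\Rb)
\longrightarrow L_{K(n-1)}\aH\longrightarrow B,
\]
which also takes $1$ to $1$. Combine it with the projection to weight one and
the collapse $Y_1=\bT_+\sma S^{2e}\to S^{2e+1}$ to get
\[
\widetilde{THH}(B[z])\longrightarrow THH(B)\sma Y_1\longrightarrow\Sigma^{2e+1}B.
\]
The composite $S^{2e+1}\simeq Y_1^{h\bT}\to Y_1\to S^{2e+1}$ has degree $\pm1$.
By Lemma~\ref{lemgen}, the trace of $\{z\}$ maps to a $p$-adic unit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmdetect}(b)]
Let $w=p^k$. The trace, the map $THH(\Rb)\to\aH$, and the projection to weight
$w$ give a map
\[
g_k\colon\tilde K(\Rb[z])\longrightarrow(\aH\sma Y_w)^{h\bT}
\simeq\Sigma(\aH\sma S^{e\rho_w})^{hC_w}\simeq\Sigma^{2ew+1}\aH^{hC_w}.
\]
The first equivalence is the Wirthm\"uller isomorphism and the second is the
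Thom isomorphism. The target is an $MU$-module, and $g_k\{z\}$ is the image of
$\xi_w$ under the unit $S\to\aH$.

The inclusion of fixed points $S^{2e}\to S^{e\rho_w}$ defines an element of
$\pi_{2e}(S^{e\rho_w})^{hC_w}\cong\pi_{2e+1}Y_w^{h\bT}$. By Lemma~\ref{lemgen},
it is a $\bZ_p$-multiple of $\xi_w$. Its image in $\pi_*\aH^{hC_w}$ is the
Euler class of $e(\rho_w-1)$, namely
\[
\varepsilon_k=\prod_{l=1}^{p^k-1}[l](t)^e .
\]
So $\varepsilon_k$ is a multiple of $g_k\{z\}$. By Lemma~\ref{lemdetect}, it
suffices to show that for every $a$ there is a $k$ with
$v_n^a\varepsilon_k\neq0$ in $\pi_*(\aH^{hC_w}/I_n)$.

The graded ring $\aO=\pi_*(\aH^{h\bT}/I_n)$ is a power series ring in $t$ over
a polynomial $\bF_p$-algebra. It is thus a domain with a $t$-adic valuation
$\nu$, and $\nu(v_n)=\nu(t\mu)=1$. Modulo $I_n$, the series $[p](s)$ is a power
series in $s^{p^n}$ whose leading term is a unit multiple of $v_ns^{p^n}$. If
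$\nu(s)=r\geq1$, the leading term has valuation $p^nr+1$, and all later terms
have valuation at least $2p^nr>p^nr+1$. By induction,
\[
r_i:=\nu\bigl([p^i](t)\bigr)=\frac{p^{n(i+1)}-1}{p^n-1}.
\]
In particular $[p^k](t)$ is not a zero divisor in $\aO$, and the Gysin sequence
gives
\[
\pi_*(\aH^{hC_w}/I_n)\cong\aO/\bigl([p^k](t)\bigr).
\]

If $l$ has $p$-adic valuation $i$, then $\nu([l](t))=r_i$. For $0\leq i<k$,
there are $(p-1)p^{k-1-i}$ such integers $l$ between $1$ and $p^k-1$. Using
$n\geq2$ to sum a geometric series, we find
\[
\nu(\varepsilon_k)=e(p-1)\sum_{i=0}^{k-1}p^{k-1-i}r_i
<\frac{e(p-1)\,p^{nk}}{p^n-1}\sum_{j\geq0}p^{j(1-n)}
=\frac{e(p-1)}{p^n-p}\cdot\frac{p^{n(k+1)}}{p^n-1}.
\]
Since $e<p^{n-1}\leq(p^n-p)/(p-1)$, the first factor on the right is a constant
less than $1$. The second factor differs from $r_k$ by $1/(p^n-1)$. Therefore
$r_k-\nu(\varepsilon_k)\to\infty$ as $k\to\infty$.

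Given $a$, choose $k$ with $a+\nu(\varepsilon_k)<r_k$. Then $v_n^a\varepsilon_k$
has smaller valuation than $[p^k](t)$, so it is nonzero in
$\aO/([p^k](t))$.
\end{proof}

\end{document}
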